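# Permutation p-values to guaranteed relative error, and deterministic knapsack counting in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The p-value of the two-sample permutation test can be computed deterministically to within a factor $1+\varepsilon$ in time $\tilde O(n)+\mathrm{poly}(1/\varepsilon)$. This holds for every data set, however small the p-value is. The same bound holds for counting knapsack solutions, where the best previous deterministic bound was $\tilde O(n^{2.4}\varepsilon^{-1.4})$. We also give fully polynomial randomized approximation schemes for the permutation p-value of an arbitrary correlation coefficient, and for convex two-sample statistics in fixed dimension. All three results rest on one inequality: for linear permutation statistics, the Chernoff bound is always tight up to a polynomial factor.

## 1. Introduction

The permutation p-value of a linear statistic is
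$$p=\frac1{n!}\,\#\Big\{\pi:\ \sum_i x_iy_{\pi(i)}\ge \sum_i x_iy_i\Big\}.$$
Geometrically, it is the fraction of a permutation orbit that lies in a spherical cap. Binary $x$ gives the two-sample test. Plain Monte Carlo needs about $1/p$ samples, which is prohibitive for the tiny p-values used in genomics.

He, Basu, Zhao and Owen [1] gave a linear-time approximation for the two-sample test and computed its mean squared error over a reference family of data sets. They pointed out that a gap remains. Neither their approximation nor its competitors gives a p-value that accounts for its own numerical error, and Monte Carlo, which does, cannot reach tiny values. We close this gap in the sense of worst-case complexity.

### Previous results

*Permutation tests.* Saddlepoint approximations [2] have small relative error asymptotically, under regularity conditions, but do not certify the answer for a given data set. Rare-event simulation is used in practice; see [3]. For general $x$, I know of no earlier polynomial-time algorithm with a relative-error guarantee.

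*Counting knapsack solutions.* The two-sample problem is the fixed-cardinality version of the #P-hard problem #Knapsack. Polynomial time for it follows by adding a counter to the dynamic program of [4]. The best bounds for #Knapsack are as follows.

| Deterministic | Time |
|---|---|
| Gopalan, Klivans, Meka, Štefankovič, Vempala, Vigoda [4] | $\tilde O(n^3\varepsilon^{-1})$ |
| Gawrychowski, Markin, Weimann [5] | $\tilde O(n^{2.5}\varepsilon^{-1.5})$ |
| Jin, Park, Saha [6] | $\tilde O(n^{2.4}\varepsilon^{-1.4})$ |
| **This paper** | $\tilde O(n)+\mathrm{poly}(1/\varepsilon)$ |

With randomness, Feng and Jin [7] obtained $\tilde O(n^{1.5}\varepsilon^{-2})$. Jin, Park and Saha improved this to $\tilde O(n\varepsilon^{-2})$ (see [8]), and Chen, Ma, Mao and Zhang [8] to $O_\delta(n+\varepsilon^{-1-\delta})$. Both [6] and [7] ask whether a deterministic algorithm can run in near-quadratic or subquadratic time.

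### New results

Write $y(S)=\sum_{i\in S}y_i$. The letters $c,C$ denote positive absolute constants. We use a word RAM whose words hold an input integer and $O(\log(n/\varepsilon))$ further bits. Counts are output in floating point.

**Theorem 1.** Given integers $y_1,\dots,y_n,m,T$ and $\varepsilon\in(0,1)$, let $Z$ be either
$$\#\{S\subseteq[n]:|S|=m,\ y(S)\le T\}\qquad\text{or}\qquad\#\{S\subseteq[n]:y(S)\le T\}.$$
A deterministic algorithm computes $\hat Z\in[Z,(1+\varepsilon)Z]$ in time $O(n\log^Cn+\varepsilon^{-C})$.

An FPRAS is a randomized algorithm that achieves relative error $\varepsilon$ with probability at least $2/3$, in time polynomial in $1/\varepsilon$ and the binary input length. A matrix $w$ is *Monge* if $w_{ij}+w_{i'j'}\le w_{ij'}+w_{i'j}$ whenever $i<i'$ and $j<j'$. Put $w(\pi)=\sum_iw_{i\pi(i)}$.

**Theorem 2.** There is an FPRAS for $\#\{\pi:w(\pi)\le T\}$, where $w$ is any integer Monge matrix.

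After sorting, $w_{ij}=-x_iy_j$ is Monge. So Theorem 2 approximates $p$ for all rational $x$ and $y$.

**Theorem 3.** Fix $d$. Given $y_1,\dots,y_n\in\mathbb Z^d$, an integer $m$, and a membership oracle for a convex set $\mathcal K\subseteq\mathbb R^d$, there is an FPRAS for $\#\{S:|S|=m,\ y(S)\notin\mathcal K\}$.

This covers the quadratic gene-set statistic $\sum_{g\in G}t_g^2$ discussed in [1], for fixed $|G|$. The running time in Theorem 3 cannot be polynomial in $d$ unless NP = RP. Indeed, if the $y_i$ are the rows of a signed vertex–edge incidence matrix, then $\|y(S)\|^2$ is the size of a cut, and deciding whether the count is zero solves Max-Bisection.

**Theorem 4.** There is an absolute constant $C_0$ with the following property. Let $w$ be a real $n\times n$ Monge matrix with $n\ge2$, and suppose $Z=\#\{\pi:w(\pi)\le T\}\ge1$. Put $W(\theta)=\sum_\pi e^{\theta(T-w(\pi))}$. Then for some $\theta\ge0$,
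$$Z\le W(\theta)\le n^{C_0}Z.$$

**Valid p-values.** A two-sided p-value is either 1 or a sum of two one-sided counts. So in both cases Theorem 1 gives $\hat p$ with $p\le\hat p\le(1+\varepsilon)p$. Under the null hypothesis, $\Pr(\hat p\le\alpha)\le\alpha$ for every $\alpha$. This is the "all inclusive" p-value sought in [1].

For Theorems 2 and 3, a median of repeated runs gives $\tilde p\in[p,(1+\varepsilon)p]$ with failure probability at most $\varepsilon/(2\,n!)$. Then $\max\{(1+\varepsilon)\tilde p,\,1/n!\}$ is a valid p-value, since $\alpha/(1+\varepsilon)+\varepsilon/(2\,n!)\le\alpha$ for $\alpha\ge1/n!$.

**Limitations.** The exponents are large and not optimized, and I make no claim of practical speed. When $1/\varepsilon$ exceeds a small power of $n$, the bound of [6] is better than that of Theorem 1.

**Sources of ideas.** Exponential tilting is classical. Its use for #Knapsack is due to Jin, Park and Saha and to [8]. The latter contains the analogue of Theorem 4 for independent bits, uses Fourier analysis of the tilted law, and treats a fixed number of distinct weights deterministically. The paths in Section 2 adapt the mountain-climbing idea of Dyer, Jerrum and Müller [9] for unweighted monotone graphs. Mixtures of tilts are a standard tool in importance sampling. The pruning in Section 7 follows [4, 5].

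## 2. The Chernoff bound is polynomially tight

We use the mountain-climbing lemma [10]. Let $f,g:[0,1]\to[0,1]$ be continuous, piecewise linear and nowhere locally constant, and suppose both fix $0$ and $1$. Then there are continuous $s,t:[0,1]\to[0,1]$, fixing $0$ and $1$, with $f\circ s=g\circ t$.

**Lemma 5.** Let $w$ be Monge. To each ordered pair $\pi\ne\pi'$ one can assign a sequence of permutations from $\pi$ to $\pi'$ such that:

1. consecutive terms differ in at most $k_0$ rows, where $k_0$ is an absolute constant;
2. each term $\rho$ has a companion permutation $\rho'$ with $w(\rho)+w(\rho')\le w(\pi)+w(\pi')$;
3. any pair $(\rho,\rho')$ arises from at most $2n^4$ pairs $(\pi,\pi')$.

*Proof.* View $\pi$ and $\pi'$ as red and blue perfect matchings between rows and columns. Their symmetric difference is a union of disjoint alternating cycles. To *switch* a set of edges is to exchange their colours. We switch the cycles one at a time, in order of their least rows, and record the red matching along the way.

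Let the current cycle have length $\ell\ge4$. Regard an edge $(i,j)$ as a point of the plane with height $i+\sqrt2\,j$. Number the edges cyclically as $e_s$, $s\in\mathbb Z/\ell\mathbb Z$, with $e_0$ lowest and $e_q$ highest, where $0<q<\ell$. Consecutive edges differ in exactly one coordinate. Joining them by segments gives two axis-parallel routes from $e_0$ to $e_q$. By the mountain-climbing lemma, two points can traverse these routes while staying at equal heights.

At any time, one of the two points has a row coordinate no larger, and a column coordinate no smaller, than the other. If it lies inside a segment, slide it to the endpoint with smaller row or larger column. Slide the other point in the opposite sense. Sampling time finely gives integer pairs $(a,b)$ running from $(0,0)$ to $(q,\ell-q)$. Each coordinate changes by at most 2 per step, and
$$e_a=(i,j),\qquad e_{-b}=(i',j'),\qquad (i-i')(j-j')\le0.\tag{1}$$

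For each $(a,b)$ we define a red matching $\rho$ and a blue matching $\rho'$. Earlier cycles are switched and later cycles are not. The current cycle is left unswitched if $a+b\le1$, and is wholly switched if $a+b\ge\ell-1$.

Otherwise $e_a$ and $e_{-b}$ are vertex-disjoint. Delete them, which leaves two paths, and switch the path $\{e_s:-b<s<a\}$. Each of the four exposed vertices now lacks exactly one colour. Row $i$ and column $j$ lie on different paths and lacked the same colour before the switch, so they now lack different colours. The same holds for row $i'$ and column $j'$.

A matching misses equally many rows and columns. Hence row $i$ and column $j'$ lack the same colour, and so do row $i'$ and column $j$. Insert $(i,j')$ and $(i',j)$ in those colours. Both colour classes are now perfect matchings.

Property 2 follows from (1) and the Monge inequality. Property 1 holds because the ends of the switched arc move a bounded distance at each step.

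For property 3, suppose we know $\rho,\rho',e_a,e_{-b}$. In the multiset $\rho+\rho'$, replace $(i,j'),(i',j)$ by $e_a,e_{-b}$. This recovers the multiset $\pi+\pi'$; in the two degenerate cases the replacement changes nothing. We then know the cycles, their order, and which one is current. The original colours of the other cycles can be read from $\rho$, and one more bit gives those of the current cycle. ∎

*Proof of Theorem 4.* The inequality $Z\le W(\theta)$ holds for all $\theta\ge0$. Let $A=\{\pi:w(\pi)\le T\}$ and $\nu_\theta(\pi)=e^{\theta(T-w(\pi))}/W(\theta)$. If $\nu_0(A)\ge1/2$, take $\theta=0$. Otherwise, since $\nu_\theta(A)\to1$ as $\theta\to\infty$, we can choose $\theta$ so that $\nu=\nu_\theta$ has $\nu(A)=1/2$.

Draw $\pi,\pi'$ independently from $\nu$. Property 2 gives $\nu(\pi)\nu(\pi')\le\nu(\rho)\nu(\rho')$. By property 3, for every set $D$ of permutations,
$$\Pr(\pi\ne\pi'\text{ and their sequence visits }D)\le2n^4\nu(D).\tag{2}$$

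Call two permutations neighbours if they differ in at most $k_0$ rows. Each has at most $n^{2k_0}$ neighbours. Put $\kappa=16n^{2k_0+4}$, and let $D_1$ be the set of $\rho$ that have a neighbour of mass greater than $\kappa\nu(\rho)$. Then $\nu(D_1)\le n^{2k_0}/\kappa=1/(16n^4)$. Also let
$$D_2=\{\rho\in A:\nu(\rho)\le\kappa/W(\theta)\}.$$

With probability $1/4$ we have $\pi\in A$ and $\pi'\notin A$. The sequence then contains consecutive terms $\rho\in A$ and $\rho^+\notin A$. Since $\nu(\rho^+)\le1/W(\theta)$, either $\rho^+\in D_1$ or $\rho\in D_2$. So (2) gives $1/4\le1/8+2n^4\nu(D_2)$, and
$$\frac1{16n^4}\le\nu(D_2)\le\frac{\kappa Z}{W(\theta)}.\qquad∎$$

### The two-sample case

Let $y_1,\dots,y_N,T$ be real. Call $S\subseteq[N]$ *feasible* if $|S|=m$ and $y(S)\le T$, and let $Z$ count the feasible sets. For $\theta\ge0$ and $\lambda\in\mathbb R$, put
$$u_i=\theta y_i-\lambda,\qquad\tau=\theta T-\lambda m,\qquad\Phi(\theta,\lambda)=e^\tau\prod_i(1+e^{-u_i}).$$
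Let the random set $X$ contain each $i$ independently with probability $p_i=1/(1+e^{u_i})$. Write $K=|X|$ and $U=u(X)$. For $|S|=m$,
$$\Pr(X=S)=e^{\theta(T-y(S))}/\Phi.\tag{3}$$
Thus every feasible set has probability at least $1/\Phi$, and
$$Z=\Phi\mu,\qquad\mu=\mathbb E\big[e^{\theta(y(X)-T)}\,\mathbf 1\{y(X)\le T,\ K=m\}\big].\tag{4}$$

**Corollary 6.** If $0<m<N$ and $Z\ge1$, then $\Phi(\theta,\lambda)\le N^{C_1}Z$ for some $\theta\ge0$ and $\lambda$. Here $C_1$ is an absolute constant.

*Proof.* Sort $y$ increasingly and apply Theorem 4 to $w_{ij}=\mathbf 1\{i\le m\}\,y_j$. Dividing by $m!(N-m)!$ gives $\theta$ with $\sum_{|S|=m}e^{\theta(T-y(S))}\le N^{C_0}Z$. By (3), the left side equals $\Phi\Pr(K=m)$ for every $\lambda$.

Choose $\lambda$ with $\mathbb EK=m$. A sum of independent Bernoulli variables with integer mean has its mean as a mode [11]. Hence $\Pr(K=m)\ge1/(N+1)$. ∎

## 3. The randomized algorithms

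*Proof of Theorem 2.* We use the theorem of Jerrum, Sinclair and Vigoda [12]. There is an FPRAS for the permanent of a nonnegative rational matrix. One can also sample permutations with probability proportional to the product of their entries, in polynomial time and to any inverse-polynomial total variation error.

By assignment duality, subtract integer row and column potentials so that $w\ge0$ and $\min_\pi w(\pi)=0$, adjusting $T$ accordingly. This preserves the Monge property. If $T<0$, return 0. Otherwise replace $T$ by $\lfloor T\rfloor+1/2$.

We have $W(\theta)\ge e^{\theta T}$ and $W(0)=n!$, so $W$ is minimized at some $\theta\le n^2/T$. Since $w\ge0$, rounding $\theta$ up to a multiple of $1/T$ increases $W$ by a factor of at most $e$. Estimate
$$W(\theta)=e^{\theta T}\operatorname{per}(e^{-\theta w_{ij}})$$
within a factor 2 at these $n^2+1$ grid points, and select the smallest estimate. By Theorem 4, the selected $\theta$ satisfies $W(\theta)\le4e\,n^{C_0}Z$ with high probability.

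Now
$$Z=W(\theta)\,\mathbb E_{\nu_\theta}\big[e^{\theta(w(\pi)-T)}\mathbf 1\{w(\pi)\le T\}\big].$$
The random variable lies in $[0,1]$ and has mean at least $n^{-C_0}/(4e)$. So $O(n^{C_0}\varepsilon^{-2})$ samples estimate its mean to relative error $\varepsilon/3$. Estimate $W(\theta)$ to the same accuracy and multiply.

Finally, the matrix entries lie in $[0,1]$ and the permanent is at least 1. Rounding the entries to $O(n\log n+\log(1/\varepsilon))$ binary places therefore changes both the permanent and $\nu_\theta$ negligibly. ∎

*Proof of Theorem 3.* Assume $0<m<n$. Let $A$ be the family to be counted, and let $Q_u$ be the law of $X$ with parameters $(u_i)$.

If $S\in A$, then $y(S)$ lies outside the convex hull of those $m$-subset sums that belong to $\mathcal K$. So some closed halfspace contains $y(S)$ and none of those sums. At most $|A|$ of the $m$-subsets have their sum in this halfspace. By Corollary 6 and (3), there is $(a,\lambda)\in\mathbb R^{d+1}$ such that $u_i=a\cdot y_i-\lambda$ satisfies
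$$Q_u(S)\ge n^{-C_1}/|A|.$$

Truncate each $u_i$ to $[-n,n]$ and round it down to a multiple of $1/n$, obtaining $u'$. In each coordinate, either outcome retains at least a fraction $e^{-1/n}/(1+e^{-n})$ of its probability. Hence $Q_{u'}\ge e^{-2}Q_u$.

The vector $u'$ is constant on each face of the arrangement of the hyperplanes $a\cdot y_i-\lambda=k/n$, for $i\in[n]$ and $|k|\le n^2$. There are $n^{O(d)}$ faces, and they can be listed in polynomial time. Let $\bar Q$ be the average of the corresponding laws $Q_{u'}$, with their coordinate probabilities approximated by dyadic rationals to relative error $1/n$.

Then $\bar Q(S)\ge n^{-O(d)}/|A|$ for all $S\in A$ simultaneously. For $S\sim\bar Q$, the variable $\mathbf 1_A(S)/\bar Q(S)$ has mean $|A|$ and is at most $n^{O(d)}|A|$. Average $n^{O(d)}\varepsilon^{-2}$ copies. ∎

## 4. The deterministic algorithm

We count feasible sets in a slightly more general instance. There are $N$ integers, and all but at most $n$ of them equal a *common value*, which is given with its multiplicity.

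This includes #Knapsack. Add $2M$ zeros, where $M=\lceil n^2/\varepsilon\rceil$, and take $m=M$. A knapsack solution of size $k\le n$ is then counted $\binom{2M}{M-k}$ times, and
$$1\ge\binom{2M}{M-k}\Big/\binom{2M}M\ge1-\frac{k^2}M\ge1-\varepsilon.$$

It suffices to achieve relative error $O(\varepsilon)$ for sufficiently small $\varepsilon$. Rescaling $\varepsilon$ and inflating the output then gives the one-sided guarantee. Fix
$$L=\log(N/\varepsilon)=O(\log(n/\varepsilon)),\qquad R=(C_1+3)L,\qquad\eta=e^{-R}.$$
In particular, $L$ exceeds any desired constant. We keep these parameters when items are deleted.

**Lemma 7 (preparation).** Suppose the $B$ distinct values are given in sorted order with their multiplicities. In $B\cdot\mathrm{poly}(L)$ operations we can either determine $Z$, or produce a new instance and a tilt $(\theta,\lambda)$ for it. The new count is $(1+O(\varepsilon))$ times the old one, and the new instance satisfies
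$$|u_i|\le R,\qquad N^2\eta\,\Phi=O(\varepsilon Z),\qquad|\mathbb EK-m|+|\mathbb EU-\tau|=O(1).\tag{5}$$
No items are added, and equal values remain equal.

*Proof.* The cases $Z=0$ and $m\in\{0,N\}$ are immediate. Otherwise translate so that $y_m=0$, adjusting $T$, and put $D=\lfloor T\rfloor+\frac12-y([m])>0$. An $m$-set $S$ is feasible exactly when $\sum_{i\in S\triangle[m]}|y_i|\le D$. So we may truncate all values to $[-2D,2D]$ and reset $T=y([m])+D$ without changing the feasible family.

By (3), $\Phi\ge e^{\theta D}$, while $\Phi(0,0)=2^N$. In minimizing $\Phi$ we may therefore assume $\theta D\le N$. For given $\theta$, the best $\lambda$ satisfies $\mathbb EK=m$, so $|\lambda|\le2\theta D+\log N\le3N$.

On this box, $\log\Phi$ is convex and $O(N)$-Lipschitz in $(\theta D,\lambda)$. Nested ternary search finds a point within $1/N$ of the minimum value, using $\mathrm{poly}(L)$ evaluations at precision $O(L)$ bits. At that point $\Phi\le eN^{C_1}Z$, by Corollary 6.

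Consider the two functions
$$s\mapsto\log\Phi(\theta,\lambda+s),\qquad s\mapsto\log\Phi((1+s)\theta,(1+s)\lambda).$$
Their derivatives at 0 are $\mathbb EK-m$ and $\tau-\mathbb EU$. Their second derivatives are $O(N)$ for $|s|\le1/2$, because $u^2e^{-|u|/2}$ is bounded. Comparing $s=0$ with $s=\pm1/N$ and using near-minimality shows that both derivatives are $O(1)$.

Now force the items with $u_i<-R$ into the set, and those with $u_i>R$ out of it. Delete these items and adjust $m$ and $T$. By (3), this loses at most $N\eta\Phi=O(\varepsilon Z)$ feasible sets. Each deletion divides $\Phi$ by $1+e^{-|u_i|}$. The two mean discrepancies change by at most $NR\eta=O(1)$ in total. This gives (5). ∎

For a prepared instance, group the items into *bins* according to $\lfloor u_i/\varepsilon\rfloor$, and give the common value a bin of its own. There are $J=O(L/\varepsilon)$ nonempty bins. Let $\bar u_i$ be the mean of $u$ over the bin of $i$, and put
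$$\sigma^2=\sum_ie^{-|\bar u_i|}(u_i-\bar u_i)^2,\qquad\Lambda=L^4/\varepsilon.$$

The algorithm rests on a dichotomy. If $\sigma$ is large, a saddlepoint formula is provably accurate. If $\sigma$ is small, the data can be replaced by few distinct values.

**Proposition 8.** If $\sigma\ge\Lambda$, then
$$Z=(1+O(\varepsilon))\,\frac{\Phi}{2\pi\sqrt{\det\Gamma}},$$
where $\Gamma$ is the covariance matrix of $(K,U)$.

**Proposition 9.** If $\sigma\le2\Lambda$, then in time $n\,\mathrm{poly}(L)+\mathrm{poly}(L/\varepsilon)$ we can construct an instance with $\mathrm{poly}(L/\varepsilon)$ distinct values and count $(1+O(\varepsilon))Z$. All but at most $n$ of its items still have a common value.

**Proposition 10.** Suppose an instance has $B$ distinct values, and all but at most $n$ of its items have a common value. Then it can be counted deterministically to relative error $O(\varepsilon)$ in $\sqrt n\,\mathrm{poly}(BL/\varepsilon)$ operations.

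*Proof of Theorem 1.* Sort the data, apply Lemma 7, and compute $\sigma$ accurately enough to certify one of the two overlapping cases. Then apply either Proposition 8, or Propositions 9 and 10.

All subset sums and feasibility comparisons are exact. After compression they involve integers of $\mathrm{poly}(L/\varepsilon)$ words. The real quantities need only $O(L)$ bits of precision, because $\det\Gamma\ge1$ in Section 5, and the dynamic program of Section 7 only adds and multiplies nonnegative masses. Exponentials, logarithms and log-factorials cost $\mathrm{poly}(L)$ at this precision. The total time is
$$n\,\mathrm{poly}(L)+\sqrt n\,\mathrm{poly}(L/\varepsilon)=O(n\log^Cn+\varepsilon^{-C}),$$
where we used $\sqrt n\,x\le n+x^2$. ∎

## 5. The saddlepoint case

*Proof of Proposition 8.* Since $\sigma>0$, we have $\theta>0$. So $\mu=\mathbb E[f(U-\tau)\mathbf 1\{K=m\}]$, where $f(z)=e^z\mathbf 1\{z\le0\}$.

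Write $\hat g(\xi)=\int g(z)e^{-\mathrm i\xi z}\,dz$. The Beurling–Selberg construction [13] gives, for each bounded interval, a continuous minorant and a continuous majorant of its indicator. Each is at $L^1$ distance $2\pi\varepsilon$ from the indicator and has Fourier transform supported in $[-1/\varepsilon,1/\varepsilon]$.

Average these functions over the intervals $[-a,0]$, $a>0$, with weight $e^{-a}\,da$. This gives $f_-\le f\le f_+$ with the same Fourier support and
$$\hat f_\pm(\xi)=(1-\mathrm i\xi)^{-1}+O(\varepsilon).$$
By Fourier inversion, $\mu$ lies between the two numbers
$$\frac1{4\pi^2}\int_{-\pi}^\pi\int_{-1/\varepsilon}^{1/\varepsilon}\hat f_\pm(\xi)\,\varphi(\alpha,\xi)\,d\xi\,d\alpha,\qquad\varphi=\mathbb E\,e^{\mathrm i\alpha(K-m)+\mathrm i\xi(U-\tau)}.\tag{6}$$

Put $v_j=p_j(1-p_j)$, which is within constant factors of $e^{-|\bar u_j|}$. Put $\psi_j=\alpha+\xi u_j$ and $q=\sum_jv_j\psi_j^2$. Then $q$ is the quadratic form of $\Gamma$. Let $\|\cdot\|$ denote distance to $2\pi\mathbb Z$. Since $|1-p_j+p_je^{\mathrm i\psi}|^2=1-2v_j(1-\cos\psi)$,
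$$|\varphi|\le\exp\Big(-c\sum_jv_j\|\psi_j\|^2\Big).\tag{7}$$

Let $|\xi|\le1/\varepsilon$. For $j,k$ in the same bin we have $|\psi_j-\psi_k|\le1$, so $|\xi|\,|u_j-u_k|\le\|\psi_j\|+\|\psi_k\|$. Squaring and averaging over the pairs in each bin gives
$$\sum_jv_j\|\psi_j\|^2\ge c\,\xi^2\sigma^2.\tag{8}$$

By homogeneity, $q\ge c\xi^2\sigma^2$ for all $(\alpha,\xi)$. Also $\sum_jv_j\ge c\sigma^2$, so some $j$ has $|\psi_j|\le C\sqrt q/\sigma$. Since all $|u_j|\le R$, it follows that
$$\max_j|\psi_j|+|\alpha|+R|\xi|\le\gamma\sqrt q,\qquad\gamma=CR/\sigma=O(\varepsilon/L^3).\tag{9}$$
In particular $\det\Gamma\ge1$. The entries of $\Gamma$ are $O(N)$, so $(\det\Gamma)^{-1/2}\ge c/N$.

Split the integral (6) into three regions.

- **$|\xi|>1/R$.** Here (7) and (8) give $|\varphi|\le e^{-cL^6}$. The contribution is $O(\varepsilon/N)$.
- **$|\xi|\le1/R$ and $q>L^2$.** Here $|\psi_j|\le\pi+1$, so $\|\psi_j\|\ge c|\psi_j|$ and $|\varphi|\le e^{-cq}$. The contribution is $O(e^{-cL^2})(\det\Gamma)^{-1/2}$.
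- **$q\le L^2$.** By (9), this whole ellipse lies within $|\alpha|\le\pi$, $|\xi|\le1/R$, and $\hat f_\pm=1+O(\varepsilon)$ on it. Taylor expansion, with (5) and (9), gives
$$\log\varphi=-\frac q2+O\Big(|\alpha|+|\xi|+\sum_jv_j|\psi_j|^3\Big)=-\frac q2+O(\varepsilon).$$

Finally, $\int_{q\le L^2}e^{-q/2}=2\pi(1-e^{-L^2/2})(\det\Gamma)^{-1/2}$. So both numbers in (6) equal $(1+O(\varepsilon))/(2\pi\sqrt{\det\Gamma})$. Apply (4). ∎

## 6. Compressing the data

Say that real random variables $Y,Y'$ are *$(\beta,\zeta)$-close* if, for all $t$,
$$\Pr(Y\le t)\le e^\beta\Pr(Y'\le t)+\zeta,$$
and the same holds with $Y$ and $Y'$ exchanged. Closeness is preserved by mixing and by adding an independent variable. A chain of $s$ such relations with $s\beta\le1$ gives $(s\beta,3s\zeta)$-closeness.

The partition in the next lemma depends only on ranks, not on the values.

**Lemma 11.** Let $M,H\ge1$ and $\beta\in(0,1)$. There is an explicit partition of $[M]$ into $\mathrm{poly}(H,\log2M,1/\beta)$ intervals with the following property. Let $y_1\le\dots\le y_M$ be any reals, and let $\tilde y$ replace each value by the mean over its interval. Then for every $k$, if $S$ is a uniform $k$-subset of $[M]$, the sums $y(S)$ and $\tilde y(S)$ are $(\beta,e^{-H})$-close.

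*Proof.* Put $h=\lceil C(H+\log2M+1/\beta)\rceil$ with $C$ large, and put $\delta=h^{-13}$.

Cut $[M]$ into *segments*, where the segment starting at $a$ has length
$$\max\{1,\ \min(a-1,\lfloor(M-a+1)/2\rfloor)\}.$$
There are $O(\log2M)$ segments. A segment of length $r\ge2$ has at least $r$ items on each side.

Cut each segment into *blocks*. The block starting at the $a$-th position of the segment has length $\max(1,\lfloor\delta a\rfloor)$, and the last block is truncated. There are $O(\delta^{-1}\log^22M)$ blocks in all.

We prove the claim for $k\le M/2$ and for any refinement of the blocks into intervals. The case $k>M/2$ follows for the mirror-image partition by complementing $S$, negating $y$ and reversing the order. The common refinement of the two partitions then works for all $k$.

We average one segment at a time, which keeps the sequence sorted. It suffices to show that each step gives
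$$\big(O(h^{-3}),\ O((M+h)e^{-h})\big)\text{-closeness}.\tag{10}$$
Let $I$ be the current segment, let $r=|I|\ge2$, and let $\omega=rk/M=\mathbb E|S\cap I|$. We use the Chernoff and Bernstein inequalities, which remain valid for sampling without replacement [14].

**Sparse case: $\omega\le h^9$.** Except with probability $e^{-h}$, we have $j=|S\cap I|\le2h^9$. Condition on $S\setminus I$, so that $S\cap I$ is a uniform $j$-subset of $I$.

Let $y^-$ and $y^+$ replace each value in $I$ by the least and the greatest value in its unrefined block. Both the old and the averaged values lie between $y^-$ and $y^+$. Fix $t$, and let $\mathcal F^\pm$ be the family of $j$-subsets of $I$ whose $y^\pm$-sum is at most $t$. We claim that
$$|\mathcal F^+|\ge\big(1-j\delta(1+\log r)\big)|\mathcal F^-|.\tag{11}$$
Since $j\delta(1+\log r)=O(h^{-3})$, this gives (10).

Let $n_1,n_2,\dots$ be the lengths of the non-singleton blocks of $I$, in order, and put $n_0=0$. These lengths are nondecreasing, except possibly the last. Mark $(n_b-n_{b-1})_+$ items of block $b$. Map its unmarked items injectively into block $b-1$, and map each singleton to itself. The resulting injection $\iota$ satisfies $y^+_{\iota(i)}\le y^-_i$. So it injects the members of $\mathcal F^-$ that have no marked item into $\mathcal F^+$.

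In a uniform member of $\mathcal F^-$, inclusion probabilities are nonincreasing in position, because replacing an item by an earlier one preserves membership. They sum to $j$. So the item at position $a$ is included with probability at most $j/a$. The items of block $b$ have positions at least $n_b/\delta$. The probability of containing a marked item is therefore at most
$$j\delta\sum_b\frac{(n_b-n_{b-1})_+}{n_b}\le j\delta(1+\log r).$$
This proves (11).

**Dense case: $\omega>h^9$.** Let $D=\max_Iy-\min_Iy$, and assume $D>0$, since otherwise nothing changes. Let $F$ be the distribution function of $y(S)$ before this step. Let $I_-$ and $I_+$ be the $r$ items immediately before and after $I$.

Put $\gamma=\sqrt{3h/\omega}$. Call $S$ *typical* if both $|S\cap I_\pm|$ lie within $\gamma\omega$ of $\omega$. This fails with probability at most $4e^{-h}$.

A *move* replaces a selected item of $I_+$ by an unselected item of $I_-$. It lowers the sum by at least $D$. Since $\omega\le r/2$, a typical set has at least $(1-\gamma)^2\omega(r-\omega)$ moves. Any set is reached by at most $(1+2\gamma)^2\omega(r-\omega)$ moves from typical sets. Double counting gives $F(t+D)\le e^{C\gamma}F(t)+4e^{-h}$. Iterating, for all $t$ and all integers $s\ge1$,
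$$F(t+sD)\le e^{Cs\gamma}\big(F(t)+4se^{-h}\big).\tag{12}$$

Let $d_i$ be the change in $y_i$ at this step. Then $\sum d_i=0$ and $|d_i|\le D$. Non-singleton blocks have length at most $\delta r$, and their ranges sum to at most $D$. Hence $\sum d_i^2\le\delta rD^2$. By Bernstein's inequality,
$$\Pr(|d(S)|>sD)\le2e^{-h}\qquad\text{for }s=\big\lceil C(\sqrt{h\delta\omega}+h)\big\rceil.$$
So the new distribution function at $t$ lies between $F(t-sD)-2e^{-h}$ and $F(t+sD)+2e^{-h}$. Moreover $s=O(M+h)$ and
$$s\gamma=O\big(h\sqrt\delta+h^{3/2}\omega^{-1/2}\big)=O(h^{-3}).$$
Now (12) gives (10). ∎

*Proof of Proposition 9.* Put $G=C\Lambda^2+R$ with $C$ large. Apply Lemma 11 in each bin, with $\beta=\varepsilon/J$ and $H=G+R$. The bin of the common value is unchanged. The result $\tilde y$ has $\mathrm{poly}(L/\varepsilon)$ distinct values. Let $\tilde Z$ be its count, with the same $m$ and $T$.

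By convexity, $\bar\Phi:=e^\tau\prod_i(1+e^{-\bar u_i})\le\Phi$. Call an $m$-set $S$ *central* if $\bar u(S)\le\tau+G$. There are at most $e^G\bar\Phi$ central sets.

Centrality depends only on how many items are taken from each bin. Given these numbers, a uniform set consists of independent uniform subsets of the bins. Chain Lemma 11 over the bins, and then sum over the central count vectors. The central contributions to $Z$ and $\tilde Z$ agree up to a factor $e^\varepsilon$ and an additive error of at most
$$3Je^{-H}e^G\Phi\le3N\eta\Phi=O(\varepsilon Z).$$

A noncentral feasible set has $u(S)\le\tau$ and $\bar u(S)>\tau+G$, so $(2u-\bar u)(S)<\tau-G$. The number of such sets is at most
$$e^{\tau-G}\prod_i\big(1+e^{-(2u_i-\bar u_i)}\big)\le e^{-G+O(\sigma^2)}\,\bar\Phi\le\eta\Phi=O(\varepsilon Z).$$
For the first inequality, expand $\log(1+e^{-u})$ at $\bar u_i$. The linear terms cancel in each bin, and the second derivative is at most $e^{-|u|}$.

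The same bound holds for $\tilde y$, because averaging preserves each bin mean and does not increase the sum of squared deviations within a bin. Thus $\tilde Z=(1+O(\varepsilon))Z$. Clearing denominators adds only $\mathrm{poly}(L/\varepsilon)$ bits. ∎

## 7. Few distinct values

*Proof of Proposition 10.* Apply Lemma 7 to this instance. If at most one value remains, the count is a binomial coefficient. Otherwise let the values be $z_1,\dots,z_B$. By (4) and (5), it suffices to compute $\mu$ with relative error $O(\varepsilon)$ and additive error $O(N\eta)$.

The numbers $K_j$ of items of value $z_j$ in $X$ are independent binomials. Let $b_j$ be the mass function of $K_j$ and $V_j$ its variance. Put $w_j=CL(1+\sqrt{V_j})$. By Bernstein's inequality, $b_j(k)<\eta$ when $|k-\mathbb EK_j|>w_j$.

Label the values so that $w_1$ is largest. Translate them so that $z_1=0$, adjusting $T$ and $\lambda$. Then choose label 2 to maximize $|z_j|w_j$. Here and below, maxima and cutoffs need only be correct within a factor 2.

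By (5), $\theta|z_2|\le2R$. At most one multiplicity exceeds $n$, so the choice of label 1 gives $w_j=O(L\sqrt n)$ for all $j\ge2$.

**Step 1: reduce modulo the first two classes.** For $j\ge3$, define integers $a_j,a_j',r_j$ by
$$z_jK_j=z_2a_j+r_j,\qquad0\le r_j<|z_2|,\qquad a_j'=K_j-a_j.$$
Let $a,a',r$ be their sums over $j\ge3$. With $\ell=K_2+a$, we have $y(X)=z_2\ell+r$ and $K=K_1+\ell+a'$. Hence $\mu=\mathbb E\Psi(a,a',r)$, where
$$\Psi(a,a',r)=\sum_\ell b_2(\ell-a)\,b_1(m-\ell-a')\,e^{\theta(z_2\ell+r-T)}\,\mathbf 1\{z_2\ell+r\le T\}\ \le1.$$
For $j\ge3$, discard the values of $K_j$ that have mass below $\eta$. This changes $\mu$ by $O(N\eta)$. By the choice of labels, each $a_j$ now ranges over an interval of length $O(w_2)$, and each $a_j'$ over an interval of length $O(w_1)$.

**Step 2: coarsen $a$ and $a'$.** Any binomial mass function $b$ with variance $V$ satisfies
$$b(k')=(1+O(\varepsilon))\,b(k)+O(\eta)\qquad\text{if }|k-k'|\le\varepsilon\sqrt V/L.\tag{13}$$
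This is trivial if $k=k'$ or if both masses are below $\eta$. Otherwise $\sqrt V\ge L/\varepsilon$, and both points lie within $O(L\sqrt V)=O(\varepsilon V)$ of the mean. At displacement $x$ from the mean in this range, with success probability $p$, the ratio of consecutive masses is
$$\frac{V-px}{V+(1-p)(x+1)}=\exp\big(O(L/\sqrt V)\big).$$
Multiplying these ratios proves (13).

For $s=1,2$, put $g_s=1+\lfloor\varepsilon\sqrt{V_s}/(BL)\rfloor$. Round each $a_j$ down to a multiple of $g_2$, and each $a_j'$ down to a multiple of $g_1$. The remainders $r_j$ stay exact.

This moves $a$ by at most $\varepsilon\sqrt{V_2}/L$ and $a'$ by at most $\varepsilon\sqrt{V_1}/L$. The indicator in $\Psi$ is unaffected. By (13), $\Psi$ changes by a factor $1+O(\varepsilon)$ and an additive $O(N\eta)$.

Since $w_s/g_s=O(BL^2/\varepsilon)$, each partial sum of the rounded pairs $(a_j,a_j')$ takes only $\mathrm{poly}(BL/\varepsilon)$ values. Finally, drop from $\Psi$ the terms with $b_2(\ell-a)<\eta$. This costs at most $\eta$ and leaves $O(L\sqrt n)$ terms.

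**Step 3: the dynamic program.** Process $j=3,\dots,B$ in turn. For each value of the partial sum $(a,a')$, store a measure on the partial sum $r$, with mass equal to the probability times $e^{\theta r}$. These weighted measures convolve when a class is added. At the end, we integrate them against $e^{-\theta r}\Psi(a,a',r)$, which is nonnegative and nonincreasing in $r$.

After each convolution, prune each measure as follows. Scan its atoms in increasing order of $r$, and keep the first. Thereafter, keep an atom whenever the cumulative mass exceeds $1+\varepsilon/B$ times its value at the last kept atom. Give the mass of each skipped atom to the next kept atom, or discard it if there is none.

Pruning preserves all cumulative masses within a factor $1+\varepsilon/B$. Such a guarantee survives sums, convolutions, and integration against nonnegative nonincreasing functions. So all the prunings together cost a factor of at most $e^\varepsilon$.

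Every atom has mass at least $\eta^B$, and the total mass is at most $e^{2RB}$. A pruned measure therefore has $O(B^2L/\varepsilon)$ atoms, and the whole table has size $\mathrm{poly}(BL/\varepsilon)$.

Each convolution, and the final evaluation, combines this table with $O(L\sqrt n)$ terms. Including sorting, the total cost is $\sqrt n\,\mathrm{poly}(BL/\varepsilon)$. ∎

This completes the proof of Theorem 1.

## References

1. H. Y. He, K. Basu, Q. Zhao, A. B. Owen. Permutation p-value approximation via generalized Stolarsky invariance. arXiv:1603.02757.
2. J. Robinson. Saddlepoint approximations for permutation tests and confidence intervals. *J. Roy. Statist. Soc. B* 44 (1982).
3. N. Golikov, V. Sukhov, G. Korotkevich, A. Sergushichev. Hash-augmented adaptive multilevel splitting Monte Carlo algorithm for accurate estimation of two-sample permutation test p-values. arXiv:2607.12853.
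4. P. Gopalan, A. Klivans, R. Meka, D. Štefankovič, S. Vempala, E. Vigoda. An FPTAS for #Knapsack and related counting problems. FOCS 2011.
5. P. Gawrychowski, L. Markin, O. Weimann. A faster FPTAS for #Knapsack. ICALP 2018; arXiv:1802.05791.
6. C. Jin, J. Park, B. Saha. Faster deterministic approximation for counting knapsack. arXiv:2610.14595.
7. W. Feng, C. Jin. Approximately counting knapsack solutions in subquadratic time. SODA 2025; arXiv:2410.22267.
8. L. Chen, B. Ma, Y. Mao, G. Zhang. Approximately counting knapsack solutions in almost linear time. arXiv:2611.41067.
9. M. Dyer, M. Jerrum, H. Müller. On the switch Markov chain for perfect matchings. *J. ACM* 64 (2017).
10. J. E. Goodman, J. Pach, C. K. Yap. Mountain climbing, ladder moving, and the ring-width of a polygon. *Amer. Math. Monthly* 96 (1989).
11. J. N. Darroch. On the distribution of the number of successes in independent trials. *Ann. Math. Statist.* 35 (1964).
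12. M. Jerrum, A. Sinclair, E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM* 51 (2004).
13. J. D. Vaaler. Some extremal functions in Fourier analysis. *Bull. Amer. Math. Soc.* 12 (1985).
14. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58 (1963), Theorem 4.
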